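\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\ep}{\epsilon}
\newcommand{\w}{\omega}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\title{On the ergodicity of generic conservative diffeomorphisms}
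\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $C^1$ generic volume preserving diffeomorphism of a closed connected manifold of dimension at least two is ergodic, and in fact weakly mixing. The same holds for symplectomorphisms and for volume preserving local diffeomorphisms. This follows from a result on random perturbations: there is a random diffeomorphism $h$, as $C^1$ close to the identity as we wish, such that for every volume preserving map $f$ the composition $f\circ h$ is almost surely mixing, with polynomial decay of correlations. No expansion or hyperbolicity is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Noise simplifies the statistical description of a dynamical system. Under non-degenerate random perturbations, finitely many ergodic stationary measures account for the time averages of almost all random orbits \cite{A00}. A central question is whether typical deterministic systems are equally simple. In general this is the subject of Palis' conjectures \cite{P00}. For volume preserving systems it is the \emph{ergodic hypothesis}.

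The usual bridge between the random and the deterministic settings is some form of expansion. Alves, Dias and Vilarinho \cite{ADV19} lift expanding absolutely continuous ergodic stationary measures of local diffeomorphisms to random Gibbs-Markov-Young structures, and relate them to the expanding measures of the unperturbed map. Results on typical deterministic systems, such as Tsujii's theorem on surface endomorphisms \cite{T05}, rest on expansion as well. In this work we build such a bridge for conservative systems without any expansion, and we use it to prove the ergodic hypothesis for maps in the $C^1$ topology.

Let us recall what is known. Oxtoby and Ulam \cite{OU41} proved in 1941 that a generic volume preserving homeomorphism is ergodic. In high regularity the corresponding statement is false, by KAM theory; see \cite{Y92}. In the $C^1$ topology, generic conservative diffeomorphisms are topologically transitive, by Bonatti and Crovisier \cite{BC04} and, in the symplectic case, by Arnaud, Bonatti and Crovisier \cite{ABC05}. Ergodicity has been obtained in the presence of hyperbolicity; see \cite{ABW09,ACW21,RRU08} and the recent \cite{C26} for partially hyperbolic systems. The result closest to ours is due to Avila, Crovisier and Wilkinson \cite{ACW16}: a $C^1$ generic volume preserving diffeomorphism \emph{with positive metric entropy} is ergodic. To our knowledge, the case in which all Lyapunov exponents vanish has remained open. By the Ma\~n\'e-Bochi theorem \cite{B02}, this is the generic case on every surface other than the torus.

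Our main result, Theorem~\ref{t.main}, provides a random conservative $C^1$ diffeomorphism $h$ such that $f\circ h$ is almost surely mixing, whatever the volume preserving map $f$. The diffeomorphism $h$ is drawn only once, and the same map $f\circ h$ is then iterated. Generic ergodicity, stated in Theorem~\ref{t.generic}, is a direct consequence.

The map $h$ is a composition of independent small translations, localized in cells of all dyadic sizes. As long as an orbit does not return very close to itself, the translations in the smallest cells act on it as independent noise. Thus $f\circ h$ imitates a random perturbation for a long time (Proposition~\ref{p.recurrence}). The difficulty is that this noise is far too weak to mix the manifold by diffusion in the time available. We overcome this in two steps. First we show that, once recurrent orbits are discarded, a power of the Markov operator has a small Hilbert-Schmidt norm (Proposition~\ref{p.HS}). Hence almost invariant sets lie close to a space of small dimension. Then we show that the boundary of such a set would have to adjust itself to many more independent translations than this dimension allows (Proposition~\ref{p.predictable}).

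Several ingredients have well-known antecedents. Theorem~\ref{t.main} is a statement of prevalence in the spirit of \cite{HSY92}. Estimating the probability of almost periodic orbits by perturbing at a point which is far from the rest of the orbit is an idea used by Kaloshin and Hunt \cite{KH07}. The Hilbert-Schmidt bound follows Nash's method \cite{N58}, combined with a form of Hardy's inequality. Deducing fast relaxation from the absence of regular almost invariant functions is reminiscent of \cite{CKRZ08}. The final Baire argument is that of \cite{H44,OU41}. The proofs of Theorems~\ref{t.main} and~\ref{t.generic} are self-contained.

Section~\ref{s.setting} contains the definitions and the statements. In Section~\ref{s.random} we construct $h$ and the random perturbations associated to it. Recurrence is estimated in Section~\ref{s.recurrence}, and the two steps above are carried out in Sections~\ref{s.spreading} and~\ref{s.predictable}. In Section~\ref{s.freezing} we return to the deterministic map and prove the main results.

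\section{Setting and main results}\label{s.setting}

\subsection{Conservative systems}
Let $M$ be a compact connected Riemannian manifold without boundary, of dimension $d\ge2$, and let $m$ be its normalized volume. A Borel map $f\colon M\to M$ is \emph{conservative} if $f_*m=m$. We denote by $\Diff^1_m(M)$ and $\End^1_m(M)$ the spaces of conservative $C^1$ diffeomorphisms and of conservative $C^1$ local diffeomorphisms. When $M$ is symplectic we take a compatible metric, so that $m$ is the Liouville measure, and denote by $\Symp^1(M)$ the space of $C^1$ symplectomorphisms. With the $C^1$ topology, these are Baire spaces.

Given a conservative map $g$ and $\varphi,\psi\in L^2(m)$, set
\[
\operatorname{Cor}_n(g;\varphi,\psi)=\Big|\int(\varphi\circ g^n)\,\psi\,dm-\int\varphi\,dm\int\psi\,dm\Big|.
\]
The map $g$ is \emph{mixing} if this tends to zero for all $\varphi,\psi$. It is \emph{weakly mixing} if the operator $\varphi\mapsto\varphi\circ g$ has no eigenfunction orthogonal to the constants. Mixing implies weak mixing, which implies ergodicity. We write $\|\varphi\|_{\rm Lip}$ for the sum of the sup norm and the Lipschitz constant of $\varphi$.

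\subsection{Almost every perturbation is mixing}
We stress that in the next result the measure $\PP$ does not depend on $f$, and that $f$ need be neither invertible nor continuous.

\begin{maintheorem}\label{t.main}
Every neighborhood of the identity in $\Diff^1_m(M)$ contains the support of a compactly supported Borel probability measure $\PP$ with the following property. For every conservative map $f\colon M\to M$ and $\PP$-almost every $h$, the map $f\circ h$ is mixing. Moreover, there is $C(f,h)>0$ such that
\[
\operatorname{Cor}_n(f\circ h;\varphi,\psi)\le C(f,h)\,\|\varphi\|_{\rm Lip}\|\psi\|_{\rm Lip}\;n^{-1/(9d^2)}
\]
for all $n\ge1$ and all Lipschitz $\varphi,\psi$. If $M$ is symplectic, then $\PP$ can be taken supported in $\Symp^1(M)$.
\end{maintheorem}

\subsection{Generic ergodicity}

\begin{maintheorem}\label{t.generic}
In each of the spaces $\Diff^1_m(M)$, $\End^1_m(M)$ and $\Symp^1(M)$, the mixing maps are dense and the weakly mixing maps contain a dense $G_\delta$ set. In particular, a generic element of each of these spaces is ergodic.
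\end{maintheorem}

By \cite{ACW16}, for a generic element of $\Diff^1_m(M)$ either all Lyapunov exponents vanish almost everywhere, or all of them are nonzero almost everywhere. By \cite{B02}, on a surface a generic element is either Anosov or has zero Lyapunov exponents almost everywhere. Since the torus is the only surface carrying Anosov diffeomorphisms, Theorem~\ref{t.generic}, Birkhoff's theorem and Ruelle's inequality give the following.

\begin{maincorollary}\label{c.dichotomy}
For a generic $f\in\Diff^1_m(M)$, the time averages of $m$-almost every point converge to $m$, and the Lyapunov exponents of $m$ are either all zero or all nonzero. On a surface other than the torus, a generic $f\in\Diff^1_m(M)$ is weakly mixing and has zero metric entropy.
\end{maincorollary}

\subsection{Higher regularity}
Theorems~\ref{t.main} and~\ref{t.generic} fail in the $C^\infty$ topology, because of persistent invariant tori \cite{Y92}. What we use from the $C^1$ topology is that a ball of radius $s$ can be moved by a distance of order $s/|\log s|^2$, at all scales $s$ simultaneously. Our argument does not cover the $C^{1+\alpha}$ topology, and we do not claim that mixing is generic.

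\section{Random diffeomorphisms and random perturbations}\label{s.random}

Multiplying the metric by a large constant, we may assume the following. The injectivity radius is larger than $100$. The volumes of two balls with the same radius $s\le1$ differ by a factor of at most~$2$. Each $c\in M$ has a chart $B(c,100)\to\RR^d$ which sends $c$ to $0$, distorts distances by a factor of at most $1.1$, and sends $m$ to a fixed multiple of Lebesgue measure. In the symplectic case we take Darboux charts, up to a constant factor.

A sequence of points is \emph{$r$-separated} if any two of its terms are at distance larger than $r$. We write $\|\cdot\|$ for the norm of $L^2(m)$, and
\[
\Var_B(a)=\inf_{t\in\RR}\int_B|a-t|^2\,dm .
\]

\subsection{Construction of the measure}
Fix a smooth function $\chi$ on $\RR^d$, equal to $1$ for $|x|\le12$ and supported in $|x|<20$. For $v\in\RR^d$, the vector field with components
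\[
\frac1{d-1}\sum_{j=1}^d\partial_j\big(\chi(x)(v_ix_j-v_jx_i)\big),\qquad i=1,\dots,d,
\]
has zero divergence and equals $v$ for $|x|<12$. In the symplectic case we use instead the Hamiltonian field of $\chi\lambda_v$, where $\lambda_v$ is the linear function with Hamiltonian field $v$. Let $T_v$ be the time-one map. Then $T_v(x)=x+v$ for $|x|\le10$ and $|v|\le1$, and $T_v$ is at $C^1$ distance $O(|v|)$ from the identity.

Fix a small $\ep_*>0$ and put $\ep_j=\ep_*(j+1)^{-2}$. For each $j\ge0$ choose a maximal $2^{-j}$-separated subset of $M$. Its points are called the \emph{cells of layer $j$}; cells of different layers are regarded as distinct. To each cell $c$ we attach a \emph{parameter} $\w_c$. The parameters are independent and uniformly distributed in $[-1,1]^d$. If $c$ is in layer $j$, let $\sigma_c$ be the diffeomorphism given in the chart of $c$ by
\[
\sigma_c(x)=2^{-j}\,T_{\ep_j\w_c}(2^jx).
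\]
It is supported in $B(c,25\cdot2^{-j})$, and on $B(c,6\cdot 2^{-j})$ it is the translation by $\ep_j2^{-j}\w_c$.

We split each layer into $J$ classes, with $J$ independent of $j$, so that the balls $B(c,25\cdot2^{-j})$ in each class are disjoint. The composition of the maps $\sigma_c$ of one class is called a \emph{stage}. Let $h_j$ be the composition of the $J$ stages of layer $j$, in a fixed order, and set
\[
h_{<j}=h_{j-1}\circ\dots\circ h_0,\qquad h_{\ge j}=\lim_{i\to\infty}h_i\circ\dots\circ h_j,\qquad h=h_{\ge0}.
\]
A stage of layer $j$ is at $C^1$ distance $O(\ep_j)$ and at $C^0$ distance $O(\ep_j2^{-j})$ from the identity. Hence the limits exist in the $C^1$ topology, uniformly in the parameters. We take $\ep_*$ so small that:
\begin{itemize}
\item any composition of consecutive stages is $2$-bi-Lipschitz;
\item the stages of layer $j$ move a point by a total distance of at most $2^{-j}/10$;
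\item $h$ always lies in the neighborhood of the identity prescribed in Theorem~\ref{t.main}.
\end{itemize}
The measure $\PP$ of Theorem~\ref{t.main} is the law of $h$. Its support is compact, because $h$ depends continuously on the parameters. From now on $C$ denotes positive constants depending only on $M$ and $\ep_*$, which may change from line to line.

\subsection{Local dependence on the parameters}

\begin{Definition}
A cell $c$ of layer $j$ is \emph{near} $x\in M$ if $\dist(c,h_{<j}(x))\le30\cdot2^{-j}$.
\end{Definition}

This relation depends only on the parameters of the layers $0,\dots,j-1$.

\begin{Lemma}\label{l.local}
Let $x,y\in M$ and $j\ge0$.
\begin{enumerate}
\item Changing the parameters of cells which are not near $x$ does not change any of the points $h_{<i}(x)$.
\item If $\dist(x,y)>120\cdot2^{-j}$, then no cell of a layer $i\ge j$ is near both $x$ and $y$.
\item Fix all parameters except that of a cell $c$ of layer $j$ with $\dist(c,h_{<j}(x))\le2^{-j}$. Then the laws of $h(x)$ and of $h_{<i}(x)$, $i>j$, are bounded by $C(2^j/\ep_j)^d\,m$.
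\end{enumerate}
\end{Lemma}

\begin{proof}
During layer $i$ the point $h_{<i}(x)$ moves by at most $2^{-i}/10$, so it only meets supports of cells near $x$. This gives (1). Item (2) holds because $h_{<i}$ is $2$-bi-Lipschitz. In (3), the point reaches the stage of $c$ at a position in $B(c,2\cdot2^{-j})$ which does not depend on $\w_c$. It is then translated by a vector uniformly distributed in a cube of side $2\ep_j2^{-j}$. The remaining stages preserve $m$ and do not depend on $\w_c$.
\end{proof}

We shall consider processes in which $h$, or some $h_{<k}$, is evaluated successively at points $y_0,\dots,y_n$. Each point is determined by the previous values and by auxiliary random variables, which are independent of the parameters.

\begin{Lemma}\label{l.fresh}
The following holds for any such process.
\begin{enumerate}
\item Conditionally on the auxiliary variables and on the cells near $y_0,\dots,y_n$ together with their parameters, the remaining parameters are independent and uniform.
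\item Let $r>0$. Declare \emph{free} some cells, all in layers $j$ with $120\cdot2^{-j}\le r$, and fix the parameters of the others. Consider a second process, in which the free parameters are drawn afresh for each evaluation. The two processes can be coupled so that they have the same points and values whenever $y_0,\dots,y_n$ is $r$-separated in one of them.
\end{enumerate}
\end{Lemma}

\begin{proof}
Perform each evaluation layer by layer, revealing only the parameters of the cells near the current point. This suffices by Lemma~\ref{l.local}(1). The decision to reveal a parameter depends only on what has been revealed before. So each newly revealed parameter is uniform and independent of the past, and (1) holds.

For (2), let the second process use the parameter $\w_c$ of the first one at the first evaluation in which it needs the free cell $c$, and independent copies afterwards. By the same observation, it has the required law. Suppose that the processes agree up to the point $y_t$, and that $y_0,\dots,y_t$ is $r$-separated. By Lemma~\ref{l.local}(2), no free cell near $y_t$ has been used before. So the values at $y_t$ agree, and we conclude by induction.
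\end{proof}

The next lemma says that a function which oscillates in a cell cannot be matched with a fixed function for most values of the parameter.

\begin{Lemma}\label{l.cell}
Let $c$ be a cell of layer $j$, let $s=2^{-j}$, and let $a,b\in L^2(m)$. Consider the function of $\w_c$ given by $\Delta=\|a-b\circ\sigma_c\|_{L^2(B(c,6s))}$. If $\Delta\le\eta$ with probability larger than $3/4$, then
\[
\Var_{B(c,3s)}(a)\le C\ep_j^{-2}\eta^2 .
\]
In particular, $\Var_{B(c,3s)}(a)\le C\ep_j^{-2}\,\EE\Delta^2$.
\end{Lemma}

\begin{proof}
We work in the chart of $c$. The Euclidean ball $E$ of radius $4s$ contains $B(c,3s)$, and its $s$-neighborhood lies in $B(c,6s)$. Let $G\subset[-1,1]^d$ be the set where $\Delta\le\eta$. If $z\in[-1/d,1/d]^d$, then the union of the cube $[-1,1]^d$ with its translate by $z$ has at most $3/2$ times the volume of the cube. So there is $\w\in G$ with $\w+z\in G$. Comparing both $a(x)$ and $a(x+\ep_jsz)$ with $b(x+\ep_js(\w+z))$, we get
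\[
\|a(\cdot+\ep_jsz)-a\|_{L^2(E)}\le2\eta .
\]
Any vector $y$ with $|y|\le8s$ is a sum of at most $C/\ep_j$ equal vectors of the form $\ep_jsz$. As $E$ is convex, it follows that $\|a(\cdot+y)-a\|_{L^2(E\cap(E-y))}\le C\eta/\ep_j$. Squaring and integrating in $y$ gives $\Var_E(a)\le C\ep_j^{-2}\eta^2$. The last assertion follows from Markov's inequality.
\end{proof}

\subsection{The associated random perturbations}
We fix a conservative map $f$ for the rest of the paper. Given an integer $\ell$, we set
\begin{equation}\label{e.scales}
\begin{gathered}
\beta=2^{-\ell},\qquad R=\beta^{4d},\qquad\rho=\beta^2R,\qquad D=\beta^{-1/10},\\
k=\ell^3,\qquad\delta=2^{-k},\qquad N=k^6 .
\end{gathered}
\end{equation}
All statements below are for $\ell$ large enough, depending only on $M$ and $\ep_*$. Notice that $\ep_j^{-1}\le Ck^2$ for $j\le k$. Notice also that $\exp(C\log^2k)$ is eventually smaller than any positive power of $1/\beta$.

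Let $H=h_{<k}$, and let $\xi_0,\xi_1,\dots$ be independent copies of $h_{\ge k}$, independent of $H$. For each $H$ we consider the random orbits
\[
x_{t+1}=f\circ\xi_t\circ H(x_t),
\]
where $x_0$ has law $m$ and is independent of all the rest. For fixed $H$ this is a Markov chain with stationary measure $m$. We denote by $\PP_H$ and $\EE_H$ the probability and the expectation for fixed $H$, and by $\PP$ and $\EE$ those in which $H$ is also averaged. The Markov operator is $P_H\varphi(x)=\EE_H(\varphi(x_1)\mid x_0=x)$.

\begin{Proposition}\label{p.mixing}
With probability at least $1-\beta^{1/20}$, the map $H$ is such that
\[
\Big\|P_H^n\varphi-\int\varphi\,dm\Big\|_{L^1}\le5\beta
\]
for all $n\ge\beta^{-9d^2}$ and all measurable $\varphi\colon M\to[-1,1]$.
\end{Proposition}

The point is that the time $\beta^{-9d^2}$ is much smaller than any power of $1/\delta$, although the noise has size less than $\delta$. The proof takes the next three sections.

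\section{Recurrence along random orbits}\label{s.recurrence}

\begin{Proposition}\label{p.recurrence}
For all $n\ge1$ and $r\ge240\delta$,
\[
\PP(x_0,\dots,x_n\text{ is not $r$-separated})\le\exp\big(C\log^2(nk)\big)\,r^d .
\]
\end{Proposition}

The exponent $d$ will be essential. We obtain it by induction: a closed loop is cut open, and the closest pair of its points yields a closed loop of at most half the length. For the induction to work we allow more general dynamics.

\begin{proof}
Let $\mathcal T$ be the class of kernels $T(x,dy)$ on $M$ such that $T(x,M)\le1$ for all $x$ and $\int T(x,\cdot)\,dm(x)\le m$. It is closed under composition. Given $T_0,T_1,\ldots\in\mathcal T$, not depending on $H$, consider the possibly killed process in which $y_0$ has law $m$ and $y_{t+1}$ has law $T_t(H(y_t),\cdot)$. Define
\[
\Theta_n=\sup\ r^{-d}\,\PP\big(\dist(y_p,y_0)\le r\text{ and }y_0,\dots,y_{p-1}\text{ is $240\delta$-separated}\big),
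\]
where the supremum is over $1\le p\le n$, $r>0$ and all such kernels. We claim that
\begin{equation}\label{e.halving}
\Theta_1\le C\qquad\text{and}\qquad\Theta_n\le C+Cn^2k^{2d+1}\,\Theta_{\lfloor n/2\rfloor}\quad\text{for }n\ge2 .
\end{equation}
If $p=1$, then Lemma~\ref{l.local}(3) with $j=0$ shows that, given $y_0$, the law of $H(y_0)$ is bounded by $Cm$. So is the law of $y_1$, and the probability above is at most $Cr^d$.

Let now $p\ge2$. We view $y_0,\dots,y_{p-1}$ as a loop, with indices modulo $p$. If it is $240\delta$-separated, then its closest pair can be written as $y_t,y_{t+q}$ with $1\le q\le p/2$. Let $j\ge0$ be the least integer with $120\cdot2^{-j}<\dist(y_t,y_{t+q})$. Then $j<k$, and the loop belongs to the set
\[
B=B_{t,q,j}=\big\{\text{loops which are $120\cdot2^{-j}$-separated and have }\dist(y_t,y_{t+q})\le C2^{-j}\big\}.
\]
There are at most $n^2k$ such sets. Let us estimate the probability $\pi$ that the loop belongs to $B$ and that the last point $y_p$ of the process satisfies $\dist(y_p,y_0)\le r$.

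Let $c(x)$ be a cell of layer $j$ closest to $h_{<j}(x)$, with ties broken by a fixed ordering. Fix a cell $c$ of layer $j$ and all parameters other than $\w_c$. Consider the loops in $B$ with $c(y_{t-1})=c$. By Lemma~\ref{l.local}(1) and (2), the values of $H$ at the other points of such a loop do not depend on $\w_c$. So, in those steps, we may replace $\w_c$ by an independent copy. After this replacement $\w_c$ occurs only in the step starting at $y_{t-1}$, and we integrate over it. By Lemma~\ref{l.local}(3), at the cost of a factor $C(2^j/\ep_j)^d$, this replaces $H(y_{t-1})$ by an independent point $y$ with law $m$. We now integrate over the remaining parameters and sum over $c$.

We are left with two arcs, driven by the same $H$. The first starts at $y_0$ and ends at $y_{t-1}$. The second starts at $y$ and ends at $y_p$. Their starting points are independent with law $m$, and we still impose $\dist(y_p,y_0)\le r$. Let $v(r)\le Cr^d$ be the largest volume of a closed ball of radius $r$, and consider the kernel
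\[
I_r(x,dx')=v(r)^{-1}\one_{\{\dist(x,x')\le r\}}\,dm(x').
\]
It belongs to $\mathcal T$. By Fubini's theorem, integrating over $y_0$ under the condition $\dist(y_p,y_0)\le r$ amounts to drawing $y_0$ from $I_r(y_p,\cdot)$ and multiplying by $v(r)$. The two arcs then form a single process $y_t,y_{t+1},\dots,y_{t-1}$, going once around the loop, in which $T_{p-1}$ is followed by $I_r$. Its initial point $y_t$ is independent of $H$ and has law bounded by $m$. Keeping only the conditions on $y_t,\dots,y_{t+q}$, we obtain
\[
\pi\le C(2^j/\ep_j)^d\,v(r)\,\Theta_{\lfloor n/2\rfloor}\,(C2^{-j})^d\le Ck^{2d}\,\Theta_{\lfloor n/2\rfloor}\,r^d .
\]
This proves \eqref{e.halving}. Iterating at most $\log_2n$ times, we get $\Theta_n\le\exp(C\log^2(nk))$.

Finally, the random orbit $(x_t)$ is a process of the above type, where $T_t(z,\cdot)$ is the law of $f(\xi_t(z))$. If it is not $r$-separated, choose $s<t$ with $\dist(x_s,x_t)\le r$ and $t-s$ minimal. Then $x_s,\dots,x_{t-1}$ is $r$-separated, and hence $240\delta$-separated. For each fixed $s$, the point $x_s$ has law $m$ whatever $H$ is. Summing over $s$ and $t$, the probability in the statement is at most $n^2\Theta_nr^d$.
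\end{proof}

\section{Separation implies spreading}\label{s.spreading}

By Lemma~\ref{l.local}(3) with $j=k$, the law of $\xi_0(z)$ is bounded by $\delta^{-2d}m$ for every $z$. Since $f$ and $\xi_0$ are conservative, the law of $f(\xi_0(z))$ has a jointly measurable density $p(z,\cdot)$ such that
\begin{equation}\label{e.density}
0\le p(z,x')\le\delta^{-2d}\quad\text{and}\quad\int p(z,x')\,dm(z)\le1\qquad\text{for all }x'.
\end{equation}
For $r>0$ define
\[
K_r(x,x')=\EE_H\big(\one_{\{x_0,\dots,x_{N-1}\text{ is $r$-separated}\}}\;p(H(x_{N-1}),x')\bigm|x_0=x\big).
\]
This is the density of the transition from $x_0$ to $x_N$ along $r$-separated orbits.

\begin{Proposition}\label{p.HS}
We have $\displaystyle\EE\iint K_R^2\,dm\,dm\le\exp(C\log^2k)$.
\end{Proposition}

The integral involves two orbits. We shall condition on the first one. The second still receives fresh noise, but this noise degenerates near the points of the first.

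\subsection{Noise which degenerates at finitely many points}
Let $R\le r\le1$, and let $Z\subset M$ be an $r$-separated set. Fix the parameters of all layers $j$ with $120\cdot2^{-j}>r$, and those of all cells of the layers $j<k$ which are near some point of $Z$. Call \emph{free} the other cells of the layers $j\le k$. In particular, all cells of layer $k$ are free. By Lemma~\ref{l.local}(1), the free parameters do not affect which cells of the layers $j<k$ are near $Z$. Define
\[
Wv=\EE\,(v\circ h_{<k+1}),
\]
where we average over the free parameters only. Both $W$ and its adjoint $W^*$ are contractions of $L^1(m)$ and of $L^2(m)$.

\begin{Lemma}\label{l.nash}
There is $\theta\ge1/(Ck^4)$ such that, for all $v\in L^2(m)$,
\[
\max\{\|Wv\|^2,\|W^*v\|^2\}\le(1-\theta)\|v\|^2+C\theta r^{-d}\|v\|_{L^1}^2 .
\]
\end{Lemma}

\begin{proof}
Put $w=Wv$ and $e=\|v\|^2-\|w\|^2$. We are going to show that
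\begin{equation}\label{e.nash}
\|w\|^2\le Ck^4e+Cr^{-d}\|v\|_{L^1}^2 .
\end{equation}

\emph{First step: $w$ is almost constant on the free cells.}
Write $h_{<k+1}=\zeta_I\circ\dots\circ\zeta_1$ as a composition of $I=J(k+1)$ stages. Set $v_I=v$ and $v_{i-1}=\EE(v_i\circ\zeta_i)$, so that $v_0=w$. Since $\zeta_i$ preserves $m$,
\[
e_i:=\|v_i\|^2-\|v_{i-1}\|^2=\EE\|v_i\circ\zeta_i-v_{i-1}\|^2,\qquad\sum_ie_i=e .
\]
Choose values of the free parameters for which the stages $\bar\zeta_i$ satisfy $\|v_i\circ\bar\zeta_i-v_{i-1}\|^2\le e_i$. Put $\Phi_i=\bar\zeta_i\circ\dots\circ\bar\zeta_1$. By the triangle inequality, $\|v_i\circ\Phi_i-w\|^2\le Ie$ for every $i$.

To a free cell $c$ of layer $j$, belonging to stage $i$, we associate the set
\[
U_c=\Phi_{i-1}^{-1}\big(B(c,3\cdot2^{-j})\big).
\]
The balls $B(c,6\cdot2^{-j})$ of a stage are disjoint. So Lemma~\ref{l.cell} gives $\sum_c\Var_{U_c}(v_{i-1}\circ\Phi_{i-1})\le Ck^4e_i$, where the sum is over the free cells of stage $i$. Replacing $v_{i-1}\circ\Phi_{i-1}$ by $w$ and summing over $i$, we get
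\begin{equation}\label{e.energy}
\mathcal E:=\sum_{c\text{ free}}\Var_{U_c}(w)\le Ck^4e+2I^2e\le Ck^4e .
\end{equation}

We shall use the following consequence of the construction. Let $j\le k$ and $y\in M$, and let $c$ be a cell of layer $j$ closest to $h_{<j}(y)$, for the chosen parameters. Then
\begin{equation}\label{e.free}
B(y,2^{-j}/2)\subset U_c\text{ and $c$ is free,}\quad\text{if $j=k$ or }120\cdot2^{-j}<\min\{r,\dist(y,Z)\}.
\end{equation}
The inclusion holds because $h_{<j}$ is $2$-Lipschitz, and $c$ is free by Lemma~\ref{l.local}(2).

\emph{Second step: away from $Z$.}
Let $V$ be the union of the Euclidean balls of radius $r/4$ in the charts of the points of $Z$. Take $j<k$ with $r/2000<2^{-j}\le r/1000$. By \eqref{e.free}, the sets $U_c$ of the free cells of layer $j$ cover $M\setminus V$. They have measure at least $r^d/C$, and each point belongs to at most $J$ of them. Since $\int_{U_c}w^2=\Var_{U_c}(w)+m(U_c)^{-1}(\int_{U_c}w)^2$, we obtain
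\begin{equation}\label{e.outside}
\|w\|^2_{L^2(M\setminus V)}\le\mathcal E+Cr^{-d}\|w\|^2_{L^1}.
\end{equation}

\emph{Third step: near $Z$.}
Let $\gamma=10^{-4}$, and let $\Psi\colon V\to M$ be given by $y\mapsto(1+\gamma)y$ in the chart of each point of $Z$. This map is injective and has Jacobian $(1+\gamma)^d$. Given $y\in V$, with norm $|y|$ in its chart, let $j\le k$ be the largest integer such that $2^{-j}\ge4\gamma|y|$. Then $\dist(y,\Psi(y))<2^{-j}/2$. If $j<k$, then $120\cdot2^{-j}<|y|/10<\min\{r,\dist(y,Z)\}$. So, by \eqref{e.free}, the points $y$ and $\Psi(y)$ lie in the same set $U_c$ for some free $c$. Comparing $w(y)$ and $w(\Psi(y))$ with the mean of $w$ on $U_c$, we get $\|w-w\circ\Psi\|^2_{L^2(V)}\le4\mathcal E$. Therefore
\[
\|w\|\le\|w\|_{L^2(M\setminus V)}+2\mathcal E^{1/2}+(1+\gamma)^{-d/2}\|w\| .
\]
Together with \eqref{e.energy} and \eqref{e.outside}, this gives \eqref{e.nash}.

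\emph{The adjoint.}
Let now $w=W^*v$ and $e=\|v\|^2-\|w\|^2$. From $2\|w\|^2=2\langle v,Ww\rangle\le\|v\|^2+\|Ww\|^2$ we get $\|w\|^2-\|Ww\|^2\le e$. Applying \eqref{e.nash} to $w$ in the place of $v$, we see that \eqref{e.nash} holds for $W^*$ too, with a larger constant. In both cases, the lemma follows by rearranging \eqref{e.nash}, with $\theta=(1+Ck^4)^{-1}$.
\end{proof}

\subsection{The Hilbert-Schmidt bound}

\begin{proof}[Proof of Proposition~\ref{p.HS}]
Say that an $R$-separated orbit $x_0,\dots,x_{N-1}$ has \emph{type} $r$ if $r$ is the largest of the numbers $R,2R,4R,\dots,1$ for which it is $r$-separated. There are at most $k$ types. By Proposition~\ref{p.recurrence}, or trivially if $r=1$,
\begin{equation}\label{e.type}
\PP(\text{type }r)\le\exp(C\log^2k)\,r^d .
\end{equation}
Write $K_R=\sum_rK^{(r)}$ according to the type. Since $K^{(r)}\le K_r$,
\begin{equation}\label{e.two}
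\EE\iint(K^{(r)})^2\,dm\,dm\le\EE\big(\one_{\{\text{type }r\}}\,K_r(x_0,x_N)\big).
\end{equation}

Condition on $x_0$, on the maps $\xi_t$, and on the parameters of the cells of $H$ near $x_0,\dots,x_{N-1}$. This determines $x_0,\dots,x_N$. If the type is $r$, condition also on the layers $j$ with $120\cdot2^{-j}>r$. By Lemma~\ref{l.fresh}(1), we are in the setting of Lemma~\ref{l.nash} with $Z=\{x_0,\dots,x_{N-1}\}$.

The quantity $K_r(x_0,x_N)$ is an expectation over a second orbit $y_0=x_0,y_1,\dots,y_{N-1}$, which has its own noise and is required to be $r$-separated. By Lemma~\ref{l.fresh}(2), its conditional mean does not change if the free parameters of $H$ are drawn afresh at each step. We then drop the separation requirement. The second orbit becomes a Markov chain with operator
\[
Q=WW',\qquad\text{where }W'v=\EE\,(v\circ f\circ h_{\ge k+1}).
\]
Thus the conditional mean of $K_r(x_0,x_N)$ is at most $\langle\varphi_0,Q^{N-2}\varphi_1\rangle$. Here $\varphi_0$ is the density of $y_1$, and $\varphi_1(y)$ is the average of $p(H(y),x_N)$ over the free parameters. By \eqref{e.density}, both functions have $L^1$ norm at most $1$ and squared $L^2$ norm at most $\delta^{-2d}$.

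The operator $W'$ and its adjoint are contractions of $L^1(m)$ and $L^2(m)$. So the inequality of Lemma~\ref{l.nash} holds for $Q$ and $Q^*$. Iterating it $n\ge N/3=k^6/3$ times, we get
\[
\max\{\|Q^{*n}\varphi_0\|^2,\|Q^n\varphi_1\|^2\}\le e^{-k^2/C}\delta^{-2d}+Cr^{-d}\le Cr^{-d}.
\]
By the Cauchy-Schwarz inequality, $\langle\varphi_0,Q^{N-2}\varphi_1\rangle\le Cr^{-d}$. In view of \eqref{e.type}, the right hand side of \eqref{e.two} is at most $\exp(C\log^2k)$. Since $K_R^2\le k\sum_r(K^{(r)})^2$, the result follows.
\end{proof}

\section{Predictable sets are trivial}\label{s.predictable}

\begin{Definition}
A measurable set $A\subset M$ is \emph{predictable} for $H$ if there are measurable sets $A^-$ and $A^+$ such that
\[
\PP_H\big(\one_{A^-}(x_0)\ne\one_A(x_N)\big)\le R^d\quad\text{and}\quad\PP_H\big(\one_A(x_0)\ne\one_{A^+}(x_N)\big)\le R^d .
\]
\end{Definition}

\begin{Proposition}\label{p.predictable}
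With probability at least $1-\beta^{1/20}$, no set $A$ with $\beta\le m(A)\le1-\beta$ is predictable for $H$.
\end{Proposition}

\subsection{Size of the boundary}
We say that a set $A$ is \emph{$\alpha$-mixed} in $\Omega\subset M$ if $\alpha\le m(A\cap\Omega)/m(\Omega)\le1-\alpha$. The next lemma is the only place where the connectedness of $M$ is used.

\begin{Lemma}\label{l.mixed}
There is $\kappa>0$ with the following property. Let $\Omega$ be a ball of radius $L\le1$, or let $\Omega=M$ and $L=1$. If $A$ is $\alpha$-mixed in $\Omega$ and $0<s\le\kappa\alpha L$, then there is a $20s$-separated set of at least $\kappa\alpha L/s$ points $x\in\Omega$ such that $A$ is $\alpha/4$-mixed in $B(x,s)$.
\end{Lemma}

\begin{proof}
The function $u(x)=m(A\cap B(x,s))/m(B(x,s))$ is continuous. Let $\Sigma$ be the set of $x\in\Omega$ with $\alpha/4\le u(x)\le1-\alpha/4$. If the conclusion fails, then $\Sigma$ is covered by fewer than $\kappa\alpha L/s$ closed balls of radius $20s$. Two intersecting closed balls are contained in a closed ball whose radius is the sum of their radii. Merging repeatedly, we cover $\Sigma$ by finitely many disjoint closed balls, each of radius at least $20s$, whose radii add up to at most $20\kappa\alpha L$.

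If $\Omega=M$, let $\Omega'$ be the complement of these balls. If $\Omega$ is a ball, first decrease its radius by at most $50\kappa\alpha L$ so that its boundary misses them, and then remove them to obtain $\Omega'$. As $d\ge2$ and $\kappa$ is small, $\Omega'$ is connected. It does not meet $\Sigma$. So, replacing $A$ by its complement if necessary, we have $u<\alpha/4$ on $\Omega'$.

Let $\Omega''$ be the set of points $y$ with $B(y,s)\subset\Omega'$. If $\kappa$ is small, then $m(\Omega\setminus\Omega'')<\alpha m(\Omega)/2$. On the other hand, Fubini's theorem gives $m(A\cap\Omega'')\le2\int_{\Omega'}u\,dm\le\alpha m(\Omega)/2$. Hence $m(A\cap\Omega)<\alpha m(\Omega)$, a contradiction.
\end{proof}

\subsection{Resampling inside a ball}
Let $j=(4d+2)\ell$, so that $2^{-j}=\rho$ and $j<k$, and put $\tau=h_j$. We observe the random orbit just before and just after this layer:
\[
X_t=h_{<j}(x_t),\qquad Y_t=\tau(X_t).
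\]
Both have law $m$ for fixed $H$. Fix an $R$-dense set $\mathcal Z\subset M$ with at most $CR^{-d}$ points. For $z\in\mathcal Z$ put $S_z=B(z,4R)$, and consider the event
\[
G_z=\big\{Y_0,\dots,Y_{N-1}\text{ is $2R$-separated, and }X_t\notin S_z\text{ for }0<t<N\big\}.
\]
Define an operator $F_z$, with adjoint $F_z^*$, by
\[
F_z\varphi(y)=\EE_H\big(\varphi(X_N)\one_{G_z}\mid Y_0=y\big),\qquad F_z^*\psi(x)=\EE_H\big(\psi(Y_0)\one_{G_z}\mid X_N=x\big).
\]
It is a contraction of $L^2(m)$. On $G_z$ the sequence $x_0,\dots,x_{N-1}$ is $R$-separated. So $F_z$ has a nonnegative kernel bounded by
\[
K(y,x)=K_R\big(h_{<j+1}^{-1}(y),h_{<j}^{-1}(x)\big),
\]
and $\iint K^2=\iint K_R^2$. Let $V_z$ and $V_z'$ be the sums of the eigenspaces of $F_z^*F_z$ and of $F_zF_z^*$, respectively, with eigenvalues larger than $1/4$. Then
\begin{equation}\label{e.dim}
\dim V_z=\dim V_z'\le4\iint K_R^2\,dm\,dm .
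\end{equation}
Moreover, if $v$ is the orthogonal projection of $\varphi$ on $V_z$, then $\|F_z\varphi\|^2\le\|v\|^2+\frac14\|\varphi-v\|^2$. That is,
\begin{equation}\label{e.projection}
\|\varphi-v\|^2\le\tfrac43\big(\|\varphi\|^2-\|F_z\varphi\|^2\big).
\end{equation}
The same holds for $F_z^*$ and $V_z'$.

Call \emph{inner} the cells of layer $j$ which lie in $B(z,3R)$. In going from $Y_0$ to $X_N$, the map $\tau$ is applied only at $X_1,\dots,X_{N-1}$, and outside $S_z$ it does not depend on the inner parameters. Therefore \emph{$F_z$, $V_z$ and $V_z'$ do not depend on the inner parameters}.

\begin{Definition}\label{d.exceptional}
A point $z\in\mathcal Z$ is \emph{exceptional} for $H$ if $\dim V_z\le4D$ and there are $v\in V_z$ and $v'\in V_z'$, of norm at most $1$, such that $a=F_z^*v'$ and $b=F_zv$ satisfy:
\begin{enumerate}
\item[(i)] $\Var_{B(x,\rho)}(a)\ge\beta^{3/2}\rho^d$ for all $x$ in a $3\rho$-separated subset of $B(z,2R)$ with at least $\beta^{-1/2}$ points;
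\item[(ii)] $\|a-b\circ\tau\|^2_{L^2(B(z,3R))}\le\beta^2\rho^d$.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{l.exceptional}
The probability that some $z\in\mathcal Z$ is exceptional is at most $\beta$.
\end{Lemma}

\begin{proof}
Fix $z$ and all parameters except the inner ones, and assume that $\dim V_z\le4D$. The unit balls of $V_z$ and $V_z'$ have $\beta\rho^{d/2}$-dense subsets with at most $\exp(C\ell D)$ elements. If $z$ is exceptional, then some $v,v'$ in these subsets satisfy (i) with the bound $\beta^{3/2}\rho^d/2$ and (ii) with the bound $9\beta^2\rho^d$.

Fix such a pair $v,v'$ satisfying this form of (i), a condition which does not involve the inner parameters. For each point $x$ in (i) choose a cell $c$ of layer $j$ with $\dist(c,x)\le\rho$. These cells are inner and distinct, and at least $\beta^{-1/2}/J$ of them belong to the same stage $\zeta$. Write $\tau=\tau''\circ\zeta\circ\tau'$, and fix the parameters of $\tau'$ and $\tau''$. Put $a'=a\circ(\tau')^{-1}$ and $b'=b\circ\tau''$. For each of the selected cells of $\zeta$ we have $\tau'(B(x,\rho))\subset B(c,3\rho)$, and so
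\[
\Var_{B(c,3\rho)}(a')\ge\beta^{3/2}\rho^d/2 .
\]
On the other hand, (ii) implies
\[
\|a'-b'\circ\sigma_c\|^2_{L^2(B(c,6\rho))}\le9\beta^2\rho^d .
\]
Since $k^4\beta^2/\beta^{3/2}\to0$ as $\ell\to\infty$, Lemma~\ref{l.cell} shows that the last inequality has probability at most $3/4$. For different cells these events are independent. Summing over $v$, $v'$ and $z$, the probability in the statement is at most
\[
CR^{-d}\exp\big(C\ell\beta^{-1/10}\big)\,(3/4)^{\beta^{-1/2}/J}\le\beta .\qedhere
\]
\end{proof}

\subsection{Predictable sets produce exceptional points}

\begin{proof}[Proof of Proposition~\ref{p.predictable}]
Combine Propositions~\ref{p.recurrence} and~\ref{p.HS} with Markov's inequality and Lemma~\ref{l.exceptional}. We find that, with probability at least $1-\beta^{1/20}$, no point is exceptional and
\begin{equation}\label{e.typical}
\iint K_R^2\,dm\,dm\le D,\qquad\PP_H(x_0,\dots,x_N\text{ is not $20R$-separated})\le DR^d .
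\end{equation}
Fix such an $H$, and suppose that $A$ is predictable with $\beta\le m(A)\le1-\beta$. We shall find an exceptional point. For $E\subset M$ write $E_X=h_{<j}(E)$ and $E_Y=\tau(E_X)$, so that
\begin{equation}\label{e.match}
\one_{A_X}=\one_{A_Y}\circ\tau .
\end{equation}
Let $\mathcal B$ be the event that $x_0,\dots,x_N$ is not $20R$-separated, or $\one_{A^-}(x_0)\ne\one_A(x_N)$, or $\one_A(x_0)\ne\one_{A^+}(x_N)$. We have $\PP_H(\mathcal B)\le3DR^d$.

\emph{Choice of the ball.}
By Lemma~\ref{l.mixed}, the set $A_X$ is $\beta/4$-mixed in at least $\kappa\beta/R$ balls of radius $R$ with $20R$-separated centers. Each of them is contained in $B(z,2R)$ for some $z\in\mathcal Z$ within distance $R$ of its center, and the corresponding sets $S_z$ are disjoint. By averaging, one of these sets $S=S_z$ satisfies both
\begin{align}
\PP_H(\mathcal B\cap\{Y_0\in S\})+\PP_H(\mathcal B\cap\{X_N\in S\})&\le C\beta^{-1}R\cdot DR^d,\label{e.ball1}\\
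\iint_{S\times M}K^2\,dm\,dm+\iint_{M\times S}K^2\,dm\,dm&\le C\beta^{-1}R\cdot D .\label{e.ball2}
\end{align}
By \eqref{e.dim} and \eqref{e.typical}, we have $\dim V_z\le4D$.

\emph{Approximation of $A$ in the ball.}
Outside $\mathcal B$, the sequences $(X_t)$ and $(Y_t)$, $0\le t\le N$, are $10R$-separated. So $G_z$ holds there unless $X_t\in S$ for some $0<t<N$. This last event has probability at most $CNR^d\le DR^d$. Moreover, it is impossible outside $\mathcal B$ if $Y_0\in S$ or $X_N\in S$, because $S$ has diameter at most $8R$ and $\dist(X_0,Y_0)\le\rho$. Putting $\varphi=\one_{A^+_X}$ and using \eqref{e.ball1}, we get
\begin{equation}\label{e.approx}
\|\one_{A_Y}-F_z\varphi\|_{L^1}\le CDR^d,\qquad\|\one_{A_Y}-F_z\varphi\|_{L^1(S)}\le C\beta^{-1}DR^{d+1}.
\end{equation}
These functions take values in $[0,1]$, and $|m(A^+)-m(A)|\le R^d$. So the first inequality gives $\|\varphi\|^2-\|F_z\varphi\|^2\le CDR^d$. By \eqref{e.projection}, the projection $v$ of $\varphi$ on $V_z$ satisfies $\|\varphi-v\|^2\le CDR^d$. Then \eqref{e.ball2} and the Cauchy-Schwarz inequality yield
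\[
\|F_z(\varphi-v)\|^2_{L^2(S)}\le C\beta^{-1}D^2R^{d+1}.
\]
By \eqref{e.scales}, we have $R^{d+1}=\beta^{2d}\rho^d\le\beta^4\rho^d$. Together with the second inequality in \eqref{e.approx}, this shows that $b=F_zv$ satisfies
\begin{equation}\label{e.b}
\|b-\one_{A_Y}\|^2_{L^2(S)}\le C\beta^{3}D^2\rho^d\le\beta^2\rho^d/4 .
\end{equation}
We repeat the argument with $F_z^*$, $\one_{A^-_Y}$ and $\one_{A_X}$ in the places of $F_z$, $\varphi$ and $\one_{A_Y}$. It gives $v'\in V_z'$, of norm at most $1$, such that $a=F_z^*v'$ satisfies
\begin{equation}\label{e.a}
\|a-\one_{A_X}\|^2_{L^2(S)}\le\beta^2\rho^d/4 .
\end{equation}

\emph{Conclusion.}
Since $\tau(B(z,3R))\subset S$, condition (ii) of Definition~\ref{d.exceptional} follows from \eqref{e.match}, \eqref{e.b} and \eqref{e.a}. To check (i), recall that $A_X$ is $\beta/4$-mixed in a ball of radius $R$ contained in $B(z,2R)$. Apply Lemma~\ref{l.mixed} to this ball with $s=\rho=\beta^2R$. We obtain a $20\rho$-separated set of at least $\kappa/(4\beta)\ge\beta^{-1/2}$ points $x\in B(z,2R)$ such that $A_X$ is $\beta/16$-mixed in $B(x,\rho)$. At these points $\Var_{B(x,\rho)}(\one_{A_X})\ge\beta\rho^d/C$, and \eqref{e.a} gives $\Var_{B(x,\rho)}(a)\ge\beta^{3/2}\rho^d$. Thus $z$ is exceptional, which is a contradiction.
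\end{proof}

\subsection{Mixing of the random perturbation}

\begin{proof}[Proof of Proposition~\ref{p.mixing}]
Let $H$ satisfy the conclusion of Proposition~\ref{p.predictable}. The sequence $\|P_H^t\varphi\|^2$ is non-increasing and lies in $[0,1]$. So there is $t\ge0$ with $t+2N\le\beta^{-9d^2}$ and
\[
\|P_H^t\varphi\|^2-\|P_H^{t+2N}\varphi\|^2\le4N\beta^{9d^2}\le\beta^{8d^2+2}=(\beta R^d)^2 .
\]
Put $u^+=P_H^t\varphi$, $u=P_H^Nu^+$ and $u^-=P_H^Nu$. By stationarity, $\EE_H|u^+(x_N)-u(x_0)|^2=\|u^+\|^2-\|u\|^2$. Hence
\[
\int_{-1}^1\PP_H\big(\one_{\{u>s\}}(x_0)\ne\one_{\{u^+>s\}}(x_N)\big)\,ds=\EE_H|u^+(x_N)-u(x_0)|\le\beta R^d,
\]
and likewise for the pair $u^-,u$. It follows that $A_s=\{u>s\}$ is predictable for all $s\in[-1,1]$ outside a set of length at most $2\beta$. For such $s$ we have $m(A_s)(1-m(A_s))\le\beta$. Therefore
\[
\Big\|u-\int\varphi\,dm\Big\|_{L^1}\le\iint|u(x)-u(y)|\,dm\,dm=2\int_{-1}^1m(A_s)\big(1-m(A_s)\big)\,ds\le5\beta .
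\]
As $P_H$ is a contraction of $L^1(m)$ which fixes the constants, the same bound holds for $P_H^n\varphi$ whenever $n\ge t+N$.
\end{proof}

\section{Freezing the noise}\label{s.freezing}

We now return to the deterministic map $g=f\circ h=f\circ h_{\ge k}\circ H$.

\begin{proof}[Proof of Theorem~\ref{t.main}]
Put $n_\ell=2^{9d^2\ell}=\beta^{-9d^2}$ and let $n_\ell\le n\le n_{\ell+1}$. Given indicator functions $\varphi$ and $\psi$, consider the random variables
\[
\Gamma=\int(\varphi\circ g^n)\,\psi\,dm\qquad\text{and}\qquad\Gamma'=\int(P_H^n\varphi)\,\psi\,dm .
\]
Fix $H$, and follow the $g$-orbits of two independent points with law $m$. Apply Lemma~\ref{l.fresh}(2) with $r=240\delta$, the free cells being those of the layers $j\ge k$. The second process in that lemma consists of two random orbits $(x_t)$ and $(x_t')$, which are independent for fixed $H$. Let $q(H)$ be the probability that $x_0,\dots,x_{n-1},x_0',\dots,x_{n-1}'$ is not $240\delta$-separated. The coupling gives
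\[
|\EE(\Gamma\mid H)-\Gamma'|\le q(H)\qquad\text{and}\qquad|\EE(\Gamma^2\mid H)-\Gamma'^2|\le q(H).
\]
Hence $\EE(\Gamma-\Gamma')^2\le3\,\EE q(H)$. For all $s$ and $t$, the points $x_s$ and $x_t'$ are independent with law $m$. Using Proposition~\ref{p.recurrence} and $\log(nk)\le C\ell$, we get
\begin{equation}\label{e.variance}
\EE(\Gamma-\Gamma')^2\le\exp(C\ell^2)\,\delta^d+Cn^2\delta^d\le\delta=2^{-\ell^3}.
\end{equation}

For each $\ell$ fix a partition $\mathcal P_\ell$ of $M$ into at most $C\beta^{-d}$ measurable sets of diameter at most $\beta$. Consider the inequalities
\begin{equation}\label{e.close}
|\Gamma-\Gamma'|\le\beta^{2d+1},
\end{equation}
where $\varphi,\psi$ range over the indicator functions of the elements of $\mathcal P_\ell$ and $n_\ell\le n\le n_{\ell+1}$. By \eqref{e.variance} and Chebyshev's inequality, the probability that one of them fails is at most $2^{C\ell-\ell^3}$. This is summable in $\ell$, and so is $\beta^{1/20}$. By the Borel-Cantelli lemma, for almost every $h$ both \eqref{e.close} and the conclusion of Proposition~\ref{p.mixing} hold for all large $\ell$.

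Fix such $h$ and $\ell$, and let $n_\ell\le n\le n_{\ell+1}$. If $\varphi,\psi\colon M\to[-1,1]$ are constant on the elements of $\mathcal P_\ell$, then \eqref{e.close} and bilinearity give $|\Gamma-\Gamma'|\le C\beta$. By Proposition~\ref{p.mixing}, it follows that $\operatorname{Cor}_n(g;\varphi,\psi)\le C\beta$. A real function with $\|\varphi\|_{\rm Lip}\le1$ is uniformly within $\beta$ of a function of this kind. So
\[
\operatorname{Cor}_n(g;\varphi,\psi)\le C\beta\,\|\varphi\|_{\rm Lip}\|\psi\|_{\rm Lip}
\]
for all Lipschitz $\varphi,\psi$. Since $\beta=2n_{\ell+1}^{-1/(9d^2)}\le2n^{-1/(9d^2)}$, this is the required estimate for all large $n$. The remaining values of $n$ are absorbed in $C(f,h)$. Mixing follows because Lipschitz functions are dense in $L^2(m)$.

In the symplectic case every $\sigma_c$ is a symplectomorphism, and so is the $C^1$ limit $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.generic}]
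Let $\mathcal X$ be one of the three spaces. If $f\in\mathcal X$ and $h$ is as in Theorem~\ref{t.main}, then $f\circ h\in\mathcal X$. Moreover, $f\circ h\to f$ in the $C^1$ topology as $h$ tends to the identity. So the mixing maps are dense in $\mathcal X$.

Let $(\varphi_i)$ be a sequence of continuous complex functions with zero mean, dense in the orthogonal complement of the constants in $L^2(m)$. For $i,q\ge1$, the set
\[
\mathcal U_{i,q}=\Big\{g\in\mathcal X:\ \Big|\int(\varphi_i\circ g^n)\,\overline{\varphi_i}\,dm\Big|<\frac1q\ \text{ for some }n\ge1\Big\}
\]
is open and contains the mixing maps. Hence $\bigcap_{i,q}\mathcal U_{i,q}$ is a dense $G_\delta$ subset of $\mathcal X$. If $g$ belongs to it, then by approximation $\inf_n|\int(\varphi\circ g^n)\overline\varphi\,dm|=0$ for every $\varphi\in L^2(m)$ with zero mean. For an eigenfunction this infimum would equal $\|\varphi\|^2>0$. Thus $g$ is weakly mixing.
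\end{proof}

\end{document}
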